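\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\mode}{\mathbin{\mathrm{mod}^*}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Av}{Av}

\title{The weighted large sieve without its power of the logarithm}
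\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2010]{Primary: 11N35, 11N36, Secondary: 60B20}
\keywords{Weighted large sieve, Parseval identity, ill-distributed sets}

\begin{abstract}
When a fixed proportion of the classes is excluded modulo every prime, the weighted large sieve bounds the number of integers left in an interval of length $N$ by $\sqrt N$ times a power of $\log N$. We replace this power by $(\log\log\log N)^2$. The squares show that the result is optimal up to this last factor. The method applies whenever about $p^\theta$ classes are excluded for a positive proportion of the primes, with $0<\theta\le1$, and beyond an explicit threshold it saves every power of $\log N$.
\end{abstract}

\maketitle

\section{Introduction and results}

The large sieve was devised by Yu.\,V.~Linnik in~\cite{Linnik} to count the integers of an interval that avoid many classes modulo every prime. For each prime $p$, let $\Lc_p$ be a proper subset of $\mathbb Z/p\mathbb Z$, and let $g$ be the multiplicative function supported on the square-free integers such that
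\[
g(p)=\frac{|\Lc_p|}{p-|\Lc_p|}.
\]
The arithmetical form of the large sieve is due to H.\,L.~Montgomery~\cite{M}. Weights were brought in by H.\,L.~Montgomery \& R.\,C.~Vaughan in~\cite{MV}, and E.~Preissmann lowered their constant in~\cite{P}. Recently, O.~Ramar\'e deduced from the Parseval identity that
\begin{equation}\label{ramare}
\Bigl|\sum_n u_n\Bigr|^2\le\frac1{L(Q)}\sum_n|u_n|^2,
\qquad
L(Q)=\sum_{q\le Q}\frac{g(q)}{N+\mathfrak c\,q(q+Q)},
\end{equation}
with $\mathfrak c=0.8986\cdots$, whenever $(u_n)$ is supported on the integers of $(M,M+N]$ that avoid $\Lc_p$ for every $p\le Q$. This is the main theorem of~\cite{R} (Theorem~1.3 therein, which also allows conditions modulo prime powers).

These versions differ in their constants; see the paper~\cite{Rodgers} by B.~Rodgers for a limitation of the approach through Hilbert's inequality. In each of them we have
\begin{equation}\label{limit}
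L(Q)\ll\sum_{q\ge1}\frac{g(q)}{N+q^2}.
\end{equation}
Our aim is to lower the order of magnitude of the bound for sieves that are large in Linnik's sense. We write $\log_2$ and $\log_3$ for the iterated logarithms.

\subsection*{A test case}
We begin with the problem that gave the method its name.

\begin{thm}\label{test}
Let $1/2<\alpha<1$ and $x_0\ge2$. Let $\Ac$ be a set of integers from $(M,M+N]$ that meets at most $\alpha p$ classes modulo every prime $p\in[x_0,\sqrt N]$. When $N$ is large enough, we have
\[
|\Ac|\ll_{\alpha,x_0}\sqrt N\,(\log_3N)^2 .
\]
\end{thm}

Here~\eqref{ramare} gives $\sqrt N(\log N)^{2-1/\alpha}$, and to our knowledge no bound of smaller order was available. The larger sieve of P.\,X.~Gallagher~\cite{G71} gives $N^\alpha$. B.~Green \& A.\,J.~Harper obtained power savings in~\cite{GH}, but under structural assumptions on the classes.

The squares satisfy the hypothesis when $x_0$ is large, so nothing better than $\sqrt N$ can hold. The inverse conjectures of H.\,A.~Helfgott \& A.~Venkatesh~\cite{HV} and of~\cite{GH} suggest that $\Oc(\sqrt N)$ is the truth. We do not prove this: the factor $(\log_3N)^2$ remains.

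\subsection*{The general result}
We fix $\theta,\delta\in(0,1]$ and $x_0\ge2$. From now on, implied constants may depend on these three parameters, and $N$ is large in terms of them. A set $\Pc$ of primes not exceeding $\sqrt N$ is said to be \emph{ample} when
\[
|\Pc\cap(x,2x]|\ge\delta x/\log x\qquad(x_0\le x\le\sqrt N/2).
\]
Let $\Zc$ be the set of the integers of $(M,M+N]$ that avoid $\Lc_p$ for every $p\le\sqrt N$.

\begin{thm}\label{main}
Assume that $g(p)\ge\delta p^{\theta-1}$ on an ample set of primes. For every complex sequence $(u_n)$ supported on $\Zc$, we have
\[
\Bigl|\sum_nu_n\Bigr|^2\ll N^{1-\theta/2}(\log_2N)^{2/\theta-2}(\log_3N)^2\sum_n|u_n|^2 .
\]
\end{thm}

By Cauchy's inequality, a statement of this shape is equivalent to a bound for $|\Zc|$, and we prove it in that form. Theorem~\ref{test} follows from the case $\theta=1$.

\subsection*{A larger saving beyond a threshold}

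\begin{thm}\label{strong}
Assume that $g(p)\ge(1+\delta)p^{\theta-1}$ on an ample set of primes. For every complex sequence $(u_n)$ supported on $\Zc$, we have
\[
\Bigl|\sum_nu_n\Bigr|^2\ll N^{1-\theta/2}\exp\biggl(-\frac{(\log N)^{\theta/2}}{(\log_2N)^4}\biggr)\sum_n|u_n|^2 .
\]
\end{thm}

Consider for instance a set that meets at most $(p+2)/3$ classes modulo every prime $p\equiv1\pmod3$, as the cubes do. The large sieve and the larger sieve both stop at $\Oc(\sqrt N)$. Theorem~\ref{strong} goes below this by every power of $\log N$.

For regular sieves, the two theorems compare with~\eqref{ramare} as follows.

\begin{cor}\label{compare}
Fix $\gamma>0$ and a union of reduced classes, to a fixed modulus, that contains a proportion $\kappa>0$ of the primes. Assume that $g(p)=\gamma p^{\theta-1}(1+\Oc(1/\log p))$ for these primes and that $\Lc_p=\emptyset$ for the others. Unless $\kappa=\gamma=1$, there is $c>0$ such that
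\[
|\Zc|\ll(\log N)^{-c}/L(Q)\qquad\text{uniformly in $Q\ge1$}.
\]
Any $c<1-\kappa\gamma$ is admissible when $\gamma\le1$, and any $c$ when $\gamma>1$. The implied constant depends on $c$ and on the fixed data.
\end{cor}

When $\theta=1$, the excluded case contains the sieve for the squares, for which~\eqref{ramare} has the right order. Our results say nothing on sieves with bounded $|\Lc_p|$.

\subsection*{On the method}
Let us take $\theta=1$. The power of $\log N$ is lost in~\eqref{ramare} because $g(q)$ is small for a typical~$q$. The moduli $q\asymp\sqrt N$ with two large prime factors have $g(q)\gg1$, but their arcs fill only a proportion $1/\log N$ of the circle. We show that, once some exceptional arcs are removed, they also carry little more than this proportion of the Parseval integral.

To this end, we use a few small primes, of product $m$, to confine $\Zc$ to a sparse set modulo~$m$. On each coset of $\frac1m\mathbb Z/\mathbb Z$, the trigonometric polynomial of $\Zc$ then lies in a space of small dimension. Our arcs cut the coset in a set that looks random, and no vector of that space can concentrate on such a set.

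This last principle comes from J.~Bourgain \& L.~Tzafriri~\cite{BT} and M.~Rudelson~\cite{Ru}. We use it through an inequality of D.~Paulin, L.~Mackey \& J.\,A.~Tropp~\cite{PMT}, and we treat a Selberg majorant as a random weight, as B.~Green \& T.~Tao do in~\cite{GT}. The exceptional arcs are handled through the equidistribution provided by the Chinese Remainder Theorem, an idea that goes back to C.~Hooley~\cite{H}, and through an iteration borrowed from~\cite{GH}. The sparseness of prime moduli was exploited earlier by D.~Wolke in~\cite{W}, for moduli much larger than~$\sqrt N$.

\section{A local lower bound}

We may assume that $M=0$. Throughout, $\Pc$ is the ample set of the theorem being proved, so that $g(p)\ge\delta p^{\theta-1}$ on~$\Pc$. Let $q$ be a square-free product of primes of~$\Pc$, and let $\Kc_q$ be the set of classes modulo~$q$ that avoid $\Lc_p$ for every $p|q$. We define
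\[
f_q(n)=\prod_{p|q}\Bigl(1-\frac p{|\Lc_p|}\mathbf 1_{\Lc_p}(n)\Bigr).
\]
This function equals $1$ on $\Kc_q$. Each factor has mean $0$ and mean square $1/g(p)$, so that
\begin{equation}\label{fourier}
f_q(n)=\sum_{a\mode q}c(a/q)e(an/q),\qquad\sum_{a\mode q}|c(a/q)|^2=\frac1{g(q)},\qquad|c(a/q)|\le1 .
\end{equation}
The next lemma is Montgomery's~\cite{M}.

\begin{lem}\label{local}
Let $S(\alpha)=\sum_nu_ne(n\alpha)$ be a finite sum over integers lying in $\Kc_q$. We have $g(q)|S(\alpha)|^2\le\sum_{a\mode q}|S(\alpha+a/q)|^2$.
\end{lem}

\begin{proof}
Since $u_n=u_nf_q(n)$, we have $S(\alpha)=\sum_{a\mode q}c(a/q)S(\alpha+a/q)$. We apply Cauchy's inequality.
\end{proof}

\section{Discarding the large Fourier coefficients}

Given $\eta\in(0,1/20]$, we set $\Pc_1=\Pc\cap(N^{1/10-\eta},N^{1/10}]$. Let $(w_p)_{p\in\Pc_1}$ be the weights proportional to $1/p$ with sum~$1$. We have $w_p\ll_\eta1/p$.

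\begin{lem}\label{flat}
There are $\eta=\eta(\theta,\delta)\in(0,1/20]$ and real-valued functions $f_p^\flat(n)=\sum_{a\mode p}c^\flat(a/p)e(an/p)$, for $p\in\Pc_1$, such that
\begin{equation}\label{flatbounds}
\sum_{a}|c^\flat(a/p)|^2\ll p^{1-\theta},\qquad\sum_a|c^\flat(a/p)|^4\ll p^{2-2\theta}N^{-2\eta},
\end{equation}
and such that all but at most $N^{1/2-\eta}$ points $n\in\Zc$ satisfy
\begin{equation}\label{detect}
\sum_{p\in\Pc_1}w_pf_p^\flat(n)\ge1/2 .
\end{equation}
\end{lem}

When $\theta<1$, we take $f_p^\flat=f_p$ and $\eta=(1-\theta)/40$, and the lemma follows from~\eqref{fourier}. We assume that $\theta=1$ in the rest of this section. As in~\cite{GH}, we shall repeatedly intersect a set with one of its translates.

Let $\Av$ denote the average over $p\in\Pc\cap(N^{1/4},N^{1/3}]$ with weights proportional to $(\log p)/p$. For a set $\Yc$ of integers, let $\tau_p(\Yc)$ be the proportion of the classes modulo~$p$ that it meets, and let $\tau(\Yc)=\Av\tau_p(\Yc)$.

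\begin{lem}\label{decrement}
There is $c_1=c_1(\delta)>0$ with the following property. When $\Yc\subset\Zc$ and $\Hc\subset[-N,N]$ both contain at least $N^{1/3}$ integers, some $h\in\Hc$ satisfies $\tau(\Yc\cap(\Yc+h))\le\tau(\Yc)-c_1$.
\end{lem}

\begin{proof}
For $\Xc\in\{\Yc,\Hc\}$, let $z_p(\Xc)/p$ be the probability that two independent random elements of $\Xc$ are congruent modulo~$p$. As in the larger sieve, we have
\[
\sum_{p\le N^{1/3}}\frac{\log p}pz_p(\Xc)=\frac1{|\Xc|^2}\sum_{x,x'\in\Xc}\ \sum_{\substack{p\le N^{1/3}\\p|x-x'}}\log p\le\log N+\Oc(1).
\]
Hence $\Av z_p(\Xc)\le C$ for some $C=C(\delta)\ge1$. The primes for which $z_p(\Yc)$ and $z_p(\Hc)$ are both at most $4C$ therefore carry at least half of the weight.

Let $p$ be such a prime. We have $1/(4C)\le\tau_p(\Yc)\le1/(1+\delta)$. When $p\nmid a$, the condition $\|ah/p\|\le1/(48C)$ defines at most $p/(16C)$ classes, and by Cauchy's inequality they contain at most half of~$\Hc$. So the mean of $\cos(2\pi ah/p)$ over $\Hc$ is at most $1-c'$, with $c'=c'(\delta)>0$. On expanding in Fourier series the characteristic function of the image of $\Yc$ modulo~$p$, we get
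\[
\frac1{|\Hc|}\sum_{h\in\Hc}\tau_p(\Yc\cap(\Yc+h))\le\tau_p(\Yc)-c'\tau_p(\Yc)(1-\tau_p(\Yc)).
\]
For the other primes, the left-hand side is at most $\tau_p(\Yc)$. It remains to average over~$p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{flat} when $\theta=1$]
We set $n_0=\lfloor1/c_1\rfloor+1$ and $\eta=28^{-n_0}$. Let $\Xi_p$ be the set of fractions $a/p$ modulo~$1$ with $|c(a/p)|>N^{-\eta}$. It is symmetric and has at most $N^{2\eta}/\delta$ elements. We obtain $f_p^\flat$ by deleting these frequencies from $f_p$, and~\eqref{flatbounds} is then clear. Let $\Zc^\sharp$ be the set of points of $\Zc$ at which~\eqref{detect} fails, and let
\[
R(h)=\sum_{p\in\Pc_1}w_p\sum_{\xi\in\Xi_p}e(h\xi).
\]
Over a full period, the inner sums are independent, real, of mean zero and $\Oc(N^{2\eta})$. The mean of $R^{10}$ is thus $\ll N^{20\eta}(\sum w_p^2)^5\ll N^{25\eta-1/2}$. The frequencies of $R^5$ have denominators at most $\sqrt N$, so the dual large sieve inequality gives
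\begin{equation}\label{tenth}
\sum_{|h|\le N}R(h)^{10}\ll N^{1/2+25\eta}.
\end{equation}

Let now $\Yc\subset\Zc^\sharp$ satisfy $|\Yc|\ge N^{1/2-\varepsilon}$, where $\eta\le\varepsilon\le1/28$, and set $v(h)=|\Yc\cap(\Yc+h)|$. Since $f_p=1$ on $\Zc$, we have
\[
\frac{|\Yc|}2\le\sum_pw_p\sum_{\xi\in\Xi_p}|c(\xi)|\Bigl|\sum_{n\in\Yc}e(n\xi)\Bigr|\le\Bigl(\frac1\delta\sum_hv(h)R(h)\Bigr)^{1/2}.
\]
H\"older's inequality and~\eqref{tenth} yield
\[
\sum_hv(h)^{10/9}\gg|\Yc|^{20/9}N^{-(1/2+25\eta)/9}\ge|\Yc|^{19/9}N^{-26\varepsilon/9}.
\]
Let $\Hc$ be the set of $h$ with $v(h)\ge|\Yc|N^{-27\varepsilon}$. As $\sum_h v(h)=|\Yc|^2$, the other values of $h$ contribute at most $|\Yc|^{19/9}N^{-3\varepsilon}$ to the left-hand side. As $v(h)\le|\Yc|$, we infer that $|\Hc|\ge|\Yc|N^{-3\varepsilon}\ge N^{1/3}$. By Lemma~\ref{decrement}, there is a subset $\Yc'\subset\Yc$ with $|\Yc'|\ge N^{1/2-28\varepsilon}$ and $\tau(\Yc')\le\tau(\Yc)-c_1$.

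If $|\Zc^\sharp|\ge N^{1/2-\eta}$, we may carry out this step $n_0$ times, starting from $\Zc^\sharp$. This makes $\tau$ negative, which is absurd.
\end{proof}

The value of $\eta$ is now fixed.

\section{The Parseval identity along cosets}

Let $m$ be a square-free product of primes of~$\Pc$. For $b$ modulo~$m$, let $\Pi_b$ be the non-negative Hermitian matrix of rank one on $\mathbb C^{\Kc_m}$ defined by
\[
\langle\Pi_bu,u\rangle=\frac1m\Bigl|\sum_{x\in\Kc_m}u_xe(bx/m)\Bigr|^2 .
\]
Matrices are compared as Hermitian forms and measured by the operator norm. We have
\[
\sum_{b\bmod m}\Pi_b=\Id,\qquad\|\Pi_b\|=\beta,\qquad\text{where}\quad\beta=\frac{|\Kc_m|}m=\Bigl(\sum_{d|m}g(d)\Bigr)^{-1}.
\]

Let $\Qc\subset(\sqrt N,2\sqrt N]$ be a set of integers coprime to~$m$, and let $\Fc\subset\mathbb R/\mathbb Z$ be the set of reduced fractions with denominator in~$\Qc$. These points are $1/(4N)$-spaced. For $\rho\in\Fc$, let $X(\rho)$ be the set of $b$ modulo~$m$ such that $\rho+b/m$ lies within $1/(4N)$ of a point of~$\Fc$. We define
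\[
\Lambda(\rho)=\Bigl\|\sum_{b\in X(\rho)}\Pi_b\Bigr\|\le1 .
\]

\begin{lem}\label{parseval}
Let $S(\alpha)=\sum_{n\in\Zc}u_ne(n\alpha)$. For every $\Lambda>0$, we have
\[
\sum_{\substack{\rho\in\Fc\\\Lambda(\rho)\le\Lambda}}|S(\rho)|^2\ll\Lambda N\sum_n|u_n|^2 .
\]
\end{lem}

\begin{proof}
Let $\Omega$ be the union of the arcs of radius $1/(8N)$ around the points of the sum. The Sobolev inequality, used as by Gallagher in~\cite{G67}, bounds the sum by
\[
\Oc\Bigl(N\int_\Omega\bigl(|S(\alpha)|^2+|S'(\alpha)/N|^2\bigr)d\alpha\Bigr).
\]
Define $u^\alpha\in\mathbb C^{\Kc_m}$ by $u_x^\alpha=\sum_{n\equiv x[m]}u_ne(n\alpha)$. Then
\[
\int_\Omega|S(\alpha)|^2d\alpha=\int_0^1\sum_{b:\ \alpha+b/m\in\Omega}\langle\Pi_bu^\alpha,u^\alpha\rangle\,d\alpha .
\]
When it is not empty, the range of $b$ is contained in a translate of some $X(\rho)$ with $\Lambda(\rho)\le\Lambda$. A translation of $b$ conjugates every $\Pi_b$ by the same diagonal unitary matrix. The integral is therefore at most $\Lambda\int_0^1\|u^\alpha\|^2d\alpha=\Lambda\sum_n|u_n|^2$. The same argument applies to $S'/N$.
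\end{proof}

\section{The neighbours of a Farey fraction}

We fix $q\in\Qc$. To $\rho=a/q\in\Fc$, we attach the integer $r=r(\rho)\in[1,q]$ such that $amr\equiv-1\pmod q$. We split $(0,q]$ into $m$ intervals of equal length, and each of them into classes modulo~$m$. The non-empty sets of integers so obtained are called \emph{cells}.

Let $\Cc$ be a cell and select $r_0\in\Cc$. For a pair $i=(h,k)$ of integers, we set $\ell_i(r)=hr+kq$. Let $I$ be the set of pairs such that
\[
1\le h\le m,\qquad\gcd(h,k)=1,\qquad|\ell_i(r_0)|\le3q,\qquad\gcd(\ell_i(r_0),m)=1 .
\]
We have $|I|\le7m$. For $i\in I$, we define $b_i$ modulo~$m$ by $b_iq\ell_i(r_0)\equiv-h$.

\begin{lem}\label{neighbours}
When $\rho=a/q$ and $r=r(\rho)\in\Cc$, we have
\[
\Lambda(\rho)\le\beta+\Bigl\|\sum_{\substack{i\in I\\|\ell_i(r)|\in\Qc}}\Pi_{b_i}\Bigr\| .
\]
\end{lem}

\begin{proof}
The class $b=0$ accounts for~$\beta$. Let $b$ be another class of $X(\rho)$. With suitable representatives, there is $a'/q'\in\Fc$ such that
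\[
\frac{a'}{q'}-\frac aq-\frac bm=\frac h{mqq'},\qquad h=m(a'q-aq')-bqq',\qquad|h|\le m .
\]
We have $h\equiv-bqq'\pmod m$, so $h\neq0$. We also have $hr\equiv q'\pmod q$, so we may write $q'=hr+kq$. With $amr+1=qv$, we find that $ma'-bq'=hv+mak$. A common divisor of $h$ and $k$ thus divides $q'$ and $ma'$, which are coprime. Finally, $hr_0+kq$ is congruent to $q'$ modulo~$m$, and its absolute value is at most $q'+q\le3q$. Hence one of $\pm(h,k)$ is an element $i$ of $I$, and it satisfies $b_i=b$ and $|\ell_i(r)|=q'$.
\end{proof}

For a prime $p\nmid mq$ and $x$ modulo~$p$, we define
\[
H(p,x)=\sum_{i\in I:\ p|\ell_i(x)}\Pi_{b_i}.
\]
For $w\ge9$, we set $1/\beta(w)=\sum_{d|m,\,9d^2\le w}g(d)$. Notice that $\beta(9m^2)=\beta$.

\begin{lem}\label{classes}
We have $\sum_{i\in I}\Pi_{b_i}\le85\Id$. When $p>w\ge9$, we have $\|H(p,x)\|\le\beta(w)$.
\end{lem}

\begin{proof}
For distinct $i=(h,k)$ and $i'=(h',k')$ in $I$, set $[i,i']=hk'-h'k$. The identity $q[i,i']=h\ell_{i'}(r)-h'\ell_i(r)$ holds for every~$r$, and it implies that
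\begin{equation}\label{det}
0<|[i,i']|\le6m,\qquad\gcd(b_i-b_{i'},m)=\gcd([i,i'],m).
\end{equation}
Fix $i_0$ and consider the other indices $i$ with $b_i=b_{i_0}$. The determinant $[i_0,i]$ is a non-zero multiple of~$m$, so it takes at most $12$ values. Two indices with the same value differ by $ni_0$ for some integer~$n$. Their determinant is $\pm n[i_0,i]$, whence $|n|\le6$. Each $b$ therefore occurs at most $1+12\cdot7$ times, and the first claim follows.

Consider next the points $b_i/m+a/d$, where $p|\ell_i(x)$, $d|m$, $9d^2\le w$ and $a$ is a reduced class modulo~$d$. They are distinct modulo~$1$. Indeed, a coincidence with $i\ne i'$ gives $m|dd'[i,i']$ by~\eqref{det}, while $p|[i,i']$. This is impossible, since $0<dd'|[i,i']|<pm$. We apply Lemma~\ref{local} with modulus $d$ at each $b_i/m$ and sum over $i$ and~$d$. This gives $H(p,x)/\beta(w)\le\sum_b\Pi_b=\Id$.
\end{proof}

We now recall the matrix Efron--Stein inequality \cite[Theorem~4.2]{PMT}.

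\begin{lem}\label{ES}
Let $F(x)$ be a Hermitian matrix depending on a finite family $x=(x_p)$ of independent random variables, each taking finitely many values. Let $x^{(p)}$ be obtained on replacing $x_p$ by an independent copy $x'_p$, and let
\[
V=\frac12\sum_p\E\bigl[(F(x)-F(x^{(p)}))^2\bigm|x\bigr].
\]
For every integer $j\ge1$, we have $\E\tr(F-\E F)^{2j}\le(4j)^j\,\E\tr V^j$.
\end{lem}

From here on, $\E$ denotes the mean value of a periodic function of $r\in\mathbb Z$. The residues $x_p$ of $r$ modulo distinct primes are independent.

\begin{lem}\label{moment}
Let $\Rc$ be a finite set of primes that exceed $w\ge9$ and do not divide $mq$. Set $\lambda=\sum_{p\in\Rc}1/p$ and $T_i(r)=\{p\in\Rc:p|\ell_i(r)\}$. Let $K\ge0$ be an integer and let
\[
F(r)=\sum_{i\in I}\nu_i(T_i(r))\,\Pi_{b_i},\qquad\text{where}\quad0\le\nu_i(T)\le(1+|T|)^K .
\]
For every integer $j\ge1$, and with $U=2+2\lambda+(2K+1)j$, we have
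\[
\E\tr(F-\E F)^{2j}\le m^2\bigl(10^4\beta(w)U^{2K+2}\bigr)^j .
\]
\end{lem}

\begin{proof}
Set $\omega=\max_i|T_i(r)|$ and $B=(2+\omega)^K$. With $H=H(p,x_p)+H(p,x_p')$, the difference $W=F(x)-F(x^{(p)})$ satisfies $-BH\le W\le BH$. Hence $W=H^{1/2}W'H^{1/2}$ with $W'$ Hermitian and $\|W'\|\le B$. By Lemma~\ref{classes}, we get
\[
W^2\le B^2\|H\|H\le2B^2\beta(w)H .
\]
The same lemma gives $\sum_pH(p,x_p)\le85\omega\Id$. It also gives $\sum_p\E H(p,x'_p)\le85\lambda\Id$, because each $\ell_i$ has at most one root modulo~$p$. Therefore
\[
V\le85\beta(w)(2+\lambda+\omega)^{2K+1}\Id .
\]
Each $|T_i|$ is a sum of independent Bernoulli variables and has mean at most~$\lambda$, so that
\begin{equation}\label{bernoulli}
\E|T_i|^n\le(\lambda+n)^n\qquad(n\ge1).
\end{equation}
It follows that $\E(2+\lambda+\omega)^{(2K+1)j}\le7m\,U^{(2K+1)j}$. The matrices have size at most~$m$, and we conclude by Lemma~\ref{ES}.
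\end{proof}

\section{Generic material for both theorems}\label{generic}

Let $\Sc$ be a set of square-free products of primes of $\Pc\setminus\Pc_1$, all coprime to~$m$. For $p\in\Pc_1$, we put $\Sc_p=\Sc\cap(\sqrt N/p,2\sqrt N/p]$. We assume that, for some $\Gamma,\sigma>0$,
\begin{equation}\label{hypS}
g(s)\ge\Gamma s^{\theta-1}\quad(s\in\Sc),\qquad|\Sc_p|\ge\sigma\sqrt N/p\quad(p\in\Pc_1).
\end{equation}
We select
\[
\Qc=\{ps:p\in\Pc_1,\ s\in\Sc_p\}.
\]
Given $q\in\Qc$, a function on $\mathbb Z$ is called \emph{short} when it is a linear combination of characteristic functions of residue classes whose moduli are coprime to $mq$ and at most $N^{\eta/4}$, the absolute values of the coefficients summing to at most $N^{\eta/4}$.

\begin{thm}\label{engine}
Assume that $m$, $1/\sigma$ and $1/\Lambda$ are at most $N^{\eta/20}$. Assume that, for every $q\in\Qc$ and every cell~$\Cc$, there is a short function $\Phi\ge0$ with $\E\Phi\le\Lambda$ such that
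\[
\rho=a/q,\quad r(\rho)\in\Cc,\quad\Phi(r(\rho))<1\quad\Longrightarrow\quad\Lambda(\rho)\le\Lambda .
\]
Then we have
\[
|\Zc|\ll\frac{\Lambda}{\sigma\Gamma}N^{1-\theta/2}+N^{1/2-\eta}.
\]
\end{thm}

For $q=ps\in\Qc$, we write $f_p^\flat(n)f_s(n)=\sum_{a\mode q}\tilde c(a/q)e(an/q)$. Let $\mu_q$ be the measure on the integers of $[1,q]$ that puts the mass $|\tilde c(a/q)|^2$ at $r(a/q)$. Its total mass satisfies
\[
|\mu_q|\ll A,\qquad\text{where}\quad A=N^{(1-\theta)/2}/\Gamma .
\]
We first show that $\mu_q$ is well distributed on average. Define
\[
E_q=\sum_{\substack{d\le N^{\eta/2}\\\gcd(d,q)=1}}\max_{\Ac}\Bigl|\mu_q(\Ac)-|\mu_q|\frac{|\Ac|}q\Bigr|,
\]
where $\Ac$ ranges over the finite arithmetic progressions of difference~$d$ inside $[1,q]$.

\begin{lem}\label{equi}
We have $\sum_{q\in\Qc}E_q\ll AN^{1/2-\eta/2}\log N$.
\end{lem}

\begin{proof}
We denote modular inverses by a bar, and set $\hat\mu_q(\xi)=\int e(\xi r/q)\,d\mu_q(r)$. A progression $\Ac$ is the preimage of an arc of length $|\Ac|/q$ under $r\mapsto\bar dr/q$. By the Erd\H os--Tur\'an inequality, the maximum in $E_q$ is
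\[
\ll AN^{-\eta}+\sum_{1\le n\le N^\eta}|\hat\mu_q(n\bar d)|/n .
\]
When $a/q=a_1/p+a_2/s$, we have $\tilde c(a/q)=c^\flat(a_1/p)c(a_2/s)$. Moreover $r\equiv-\overline{ma_1s}\pmod p$, while the class of $r$ modulo~$s$ does not depend on~$a_1$. So $\hat\mu_q$ factors. On bounding the factor modulo~$s$ trivially, we get
\[
|\hat\mu_q(\xi)|\ll Ap^{\theta-1}\bigl|\phi_p(\xi\,\overline{ms^2})\bigr|,\qquad\phi_p(u)=\sum_{a\mode p}|c^\flat(a/p)|^2e(-u\bar a/p).
\]
By the Parseval identity and~\eqref{flatbounds}, the mean of $p^{\theta-1}|\phi_p(u)|$ over $u$ modulo~$p$ is $\Oc(N^{-\eta})$. We have $p\nmid nd$ and $\sqrt N/p\ge p$. As $s$ runs through $\Sc_p$, the residue $n\overline{dms^2}$ thus takes each value $\Oc(\sqrt N/p^2)$ times, and so
\[
\sum_{s\in\Sc_p}|\hat\mu_{ps}(n\bar d)|\ll AN^{1/2-\eta}/p,
\]
the sum being restricted to $s$ coprime to~$d$. It remains to sum over $n$, $d$ and~$p$.
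\end{proof}

\begin{proof}[Proof of Theorem~\ref{engine}]
Let $B_q$ be the sum of $|\tilde c(a/q)|^2$ over the $a$ such that $\Lambda(a/q)>\Lambda$. A class modulo~$d$, with $d$ coprime to~$m$, meets a cell $\Cc$ in a progression of difference $md$ that has $|\Cc|/d+\Oc(1)$ terms. For the function $\Phi$ attached to $\Cc$, this gives
\[
\int_\Cc\Phi\,d\mu_q=|\mu_q|\frac{|\Cc|}q\,\E\Phi+\Oc\bigl(N^{\eta/4}(E_q+A/q)\bigr).
\]
On summing over the cells, we get $B_q\ll A\Lambda+m^2N^{\eta/4}(E_q+A/q)$.

Set $\pi_q=w_p/|\Sc_p|$ for $q=ps$. These weights sum to~$1$ and are $\Oc(1/(\sigma\sqrt N))$. Lemma~\ref{equi} yields
\begin{equation}\label{bad}
\sum_q\pi_qB_q\ll A\Lambda+Am^2\sigma^{-1}N^{-\eta/4}\log N\ll A\Lambda .
\end{equation}
Let $\Zc^\flat$ be the set of points of $\Zc$ that satisfy~\eqref{detect}, and let $S(\alpha)=\sum_{n\in\Zc^\flat}e(n\alpha)$. Since $f_s=1$ on~$\Zc$, we have
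\[
\frac{|\Zc^\flat|}2\le\sum_{q\in\Qc}\pi_q\sum_{a\mode q}|\tilde c(a/q)|\,|S(a/q)| .
\]
We apply Cauchy's inequality separately to the fractions with $\Lambda(a/q)\le\Lambda$ and to the others. For the former we use Lemma~\ref{parseval}. For the latter we use~\eqref{bad} and Lemma~\ref{parseval} with $1$ in place of~$\Lambda$. We reach
\[
|\Zc^\flat|\ll\Bigl(\frac A{\sigma\sqrt N}\Bigr)^{1/2}\bigl(\Lambda N|\Zc^\flat|\bigr)^{1/2}+\Bigl(\frac{A\Lambda}{\sigma\sqrt N}\Bigr)^{1/2}\bigl(N|\Zc^\flat|\bigr)^{1/2}.
\]
Hence $|\Zc^\flat|\ll A\Lambda\sqrt N/\sigma$, and Lemma~\ref{flat} accounts for the rest of~$\Zc$.
\end{proof}

In both applications, $m$ is the product of the primes of $\Pc\cap(y,2y]$, for some large $y\le\sqrt{\log N}$. We then have
\begin{equation}\label{m}
\delta y\le\log m\le2y,\qquad\beta\le\exp(-c_2y^\theta/\log y),
\end{equation}
with $c_2=c_2(\delta)>0$. We also set
\begin{equation}\label{j}
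j=\lceil10c_2^{-1}y^{1-\theta}\log y\rceil,\qquad\text{so that}\qquad m^2\beta^{j/2}\le e^{-y}.
\end{equation}

\section{Proof of Theorem~\ref{main}}

We take $y=(\log_2N)^{2/\theta}$ and $\Sc=\Pc\cap(N^{1/3},\sqrt N]$. Then~\eqref{hypS} holds with $\Gamma=\delta$ and $\sigma=\delta/\log N$, and we have $j\ll(\log_2N)^{2/\theta-2}\log_3N$. It is therefore enough to verify the hypothesis of Theorem~\ref{engine} with
\begin{equation}\label{target}
\Lambda=\frac{Cj\log y}{\log N},
\end{equation}
where $C$ is a large constant.

\subsection*{A majorant for the moduli}
We define
\[
t=\lceil6/\theta\rceil,\qquad z_0=9(2y)^{2t},\qquad z_1=9m^2,\qquad D=N^{\eta/(40j)},\qquad K=2\lceil3\log_2N\rceil .
\]
The divisors of $m$ with $t$ prime factors show that $1/\beta(z_0)\gg(y^\theta/\log y)^t$. Hence $\beta(z_0)\le y^{-5}$, while $\beta(z_1)=\beta$.

Let $\chi$ be the characteristic function of the integers with no prime factor in $(z_0,z_1]$. Let $\Dc$ be the set of square-free $d\le D$ that have at most $K/2$ prime factors, all larger than~$z_1$. This set is closed under taking divisors. Selberg's construction provides real numbers $\lambda_d$, with $\lambda_1=1$ and $|\lambda_d|\le1$, such that
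\[
\nu(n)=\Bigl(\sum_{d\in\Dc,\ d|n}\lambda_d\Bigr)^2\quad\text{has mean value}\quad\frac1G,\qquad G=\sum_{d\in\Dc}\frac1{\varphi(d)} .
\]
Without the restriction on the number of prime factors, $G$ would be at least $\prod_{p\le z_1}(1-1/p)\log D$. The restriction removes at most $2^{-K/2}\prod_{p\le D}(1+2/(p-1))=o(1)$. Thus
\begin{equation}\label{G}
G\gg\frac{\log N}{jy}.
\end{equation}
The prime factors of the elements of $\Qc$ exceed~$D$, so $\chi(n)\nu(n)=1$ when $|n|\in\Qc$.

\subsection*{Two moments}
We fix $q\in\Qc$ and a cell. Let $i=(h,k)\in I$. Modulo a prime $p\le D$, the form $\ell_i$ has one root when $p\nmid h$ and none otherwise. Since $h\le m$ has $\Oc(y)$ prime factors, we find that
\begin{equation}\label{means}
\E\nu(\ell_i)=\frac1G,\qquad\E\chi(\ell_i)=\prod_{\substack{z_0<p\le z_1\\p\nmid h}}\Bigl(1-\frac1p\Bigr)\ll\frac{\log y}y .
\end{equation}
We consider the two matrix-valued functions of~$r$
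\[
\Delta_0=\sum_{i\in I}\bigl(\chi(\ell_i)-\E\chi(\ell_i)\bigr)\Pi_{b_i},\qquad
\Delta_1=\sum_{i\in I}\chi(\ell_i)\Bigl(\nu(\ell_i)-\frac1G\Bigr)\Pi_{b_i}.
\]
With $j_0=\lceil y\rceil$, which is at least~$j$, we set
\[
\Phi_0=\tr(y\Delta_0)^{2j_0}+\tr(\Delta_1\log N)^{2j}.
\]
When $\Phi_0(r)<1$, we have $\|\Delta_0\|<1/y$ and $\|\Delta_1\|<1/\log N$. By~\eqref{G}, \eqref{means} and Lemma~\ref{classes}, this implies that
\[
\Bigl\|\sum_{i\in I}\chi(\ell_i(r))\nu(\ell_i(r))\Pi_{b_i}\Bigr\|
\le\|\Delta_1\|+\frac1G\Bigl(\|\Delta_0\|+\Oc\Bigl(\frac{\log y}y\Bigr)\Bigr)\ll\frac{j\log y}{\log N}.
\]
As $\beta\le1/\log N$, Lemma~\ref{neighbours} then gives $\Lambda(\rho)\le\Lambda$, provided that $r=r(\rho)$ lies in the cell and that $C$ is large enough.

We apply Lemma~\ref{moment} to the primes of $(z_0,z_1]$, with $0$ and $j_0$ in place of $K$ and~$j$. Here $U\ll y$, so
\[
\E\tr(y\Delta_0)^{2j_0}\le m^2\bigl(\Oc(y^4\beta(z_0))\bigr)^{j_0}\le e^{-y}.
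\]
We next fix $r$ modulo the primes up to $z_1$, which fixes every $\chi(\ell_i)$, and apply the same lemma to the primes of $(z_1,D]$. This time
\[
10^4U^{2K+2}(\log N)^2\le\exp\bigl(\Oc(\log_2N\log_3N)\bigr)\le\beta^{-1/2}
\]
by~\eqref{m}. So~\eqref{j} gives $\E\tr(\Delta_1\log N)^{2j}\le e^{-y}$. In all, $\E\Phi_0\le2e^{-y}$.

\subsection*{Making $\Phi_0$ short}
We expand both traces and every factor~$\nu$, and take real parts. This expresses $\Phi_0$ as a sum of terms
\begin{equation}\label{terms}
\xi\,\mathbf 1_{r\equiv x[d]}\ \chi(\ell_{i_1}(r))\cdots\chi(\ell_{i_v}(r)).
\end{equation}
Here $\xi$ is real, $v\le2j_0$, and $d\le D^{4j}=N^{\eta/10}$ has all its prime factors in $(z_1,D]$. There are $\exp(\Oc(y^2))$ tuples of indices, and the trace of a product of matrices $\Pi_b$ has modulus at most~$1$. Hence
\[
\sum|\xi|\le N^{\eta/10}\exp(\Oc(y^2)),\qquad\sum|\xi|/d\le\exp(\Oc(y^2)).
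\]
For the second bound we have used that the terms of $\nu(\ell_i)$ add up in absolute value to at most $(1+|T_i|)^K$, where $T_i$ refers to the primes of $(z_1,D]$, and that $\E(1+|T_i|)^{2Kj}\le\exp(\Oc(y))$ by~\eqref{bernoulli}.

The product of the $\chi$'s in~\eqref{terms} sifts at most $2j_0$ classes modulo each prime of $(z_0,z_1]$. Let $n=\lceil y^3\rceil$. On truncating the inclusion--exclusion formula after $n$ and after $n+1$ steps, we get a majorant and a minorant whose means differ by at most
\[
\frac1{(n+1)!}\Bigl(2j_0\sum_{p\le z_1}\frac1p\Bigr)^{n+1}\le e^{-y^3}.
\]
Each of them involves at most $z_1^{2n+2}=N^{o(1)}$ classes, with coefficients $\pm1$, and with moduli at most $z_1^{n+1}$ and coprime to $dmq$. We insert the majorant in~\eqref{terms} when $\xi>0$ and the minorant otherwise. The outcome is a short function $\Phi\ge\Phi_0$ with $\E\Phi\le3e^{-y}\le\Lambda$. Theorem~\ref{engine} applies with~\eqref{target}, and Theorem~\ref{main} follows.\qed

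\medskip
When $\theta=1$, the two factors $\log_3N$ come from the primes that the majorant ignores, namely those below $z_0$ and those above~$D$.

\section{Proof of Theorem~\ref{strong} and of Corollary~\ref{compare}}

\begin{proof}[Proof of Theorem~\ref{strong}]
We now take
\[
y=\sqrt{\log N},\qquad K=\lceil y^\theta/(\log y)^3\rceil,\qquad z=9m^2,\qquad\Rc_0=\Pc\cap(z,z^2].
\]
By~\eqref{m} and~\eqref{j}, we have $Kj\log z\ll y^2/(\log y)^2$, so that
\begin{equation}\label{level}
z^{4Kj}=N^{o(1)}.
\end{equation}
Let $\Dc$ be the set of products of $K$ distinct primes of $\Rc_0$, and let $\sigma_0=\sum_{d\in\Dc}1/d$. Since $\sum_{p\in\Rc_0}1/p\asymp1$ and $K=o(z)$, we have
\[
\exp(-\Oc(K\log y))\le\sigma_0\le1 .
\]
We select $\Sc=\{dp':d\in\Dc,\ p'\in\Pc,\ p'>N^{1/3}\}$. Then~\eqref{hypS} holds with $\Gamma=(1+\delta)^K$ and $\sigma=\delta\sigma_0/\log N$.

Fix $q\in\Qc$ and a cell. Let $\Rc$ be the set of primes of $\Rc_0$ that do not divide~$q$, and define $T_i(r)$ as in Lemma~\ref{moment}. We set
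\[
F(r)=\sum_{i\in I}\binom{|T_i(r)|}K\Pi_{b_i},\qquad\Phi=\tr\bigl((F-\E F)/\sigma_0\bigr)^{2j}.
\]
The binomial coefficient counts the $d\in\Dc$ coprime to~$q$ that divide $\ell_i(r)$. Hence $\E F\le85\sigma_0\Id$, and $\Phi$ is short by~\eqref{level}. In Lemma~\ref{moment} we have $\beta(z)=\beta$ and
\[
10^4U^{2K+2}\sigma_0^{-2}\le\exp(\Oc(K\log y))\le\beta^{-1/2}.
\]
Therefore $\E\Phi\le e^{-y}\le\sigma_0$ by~\eqref{j}.

Let $r=r(\rho)$ lie in the cell. It is coprime to~$q$, so a common prime factor of $q$ and $\ell_i(r)=hr+kq$ divides~$h$ and is at most~$m$. When $|\ell_i(r)|\in\Qc$, its $K$ prime factors from $\Rc_0$ thus all belong to $\Rc$, and the coefficient of $\Pi_{b_i}$ in $F(r)$ is~$1$. If moreover $\Phi(r)<1$, Lemma~\ref{neighbours} gives
\[
\Lambda(\rho)\le\beta+\|F(r)\|\le87\sigma_0 .
\]
Theorem~\ref{engine} with $\Lambda=87\sigma_0$ now yields
\[
|\Zc|\ll N^{1-\theta/2}(1+\delta)^{-K}\log N+N^{1/2-\eta},
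\]
which is stronger than our claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{compare}]
The classical upper bound for non-negative multiplicative functions (see for instance \cite[Lemma~8.1]{R}) gives
\[
\sum_{q\le x}g(q)q^{1-\theta}\ll\frac x{\log 2x}\prod_{p\le x}\bigl(1+g(p)p^{-\theta}\bigr)\ll x(\log2x)^{\kappa\gamma-1}.
\]
A dyadic summation in~\eqref{limit} shows that $1/L(Q)\gg N^{1-\theta/2}(\log N)^{1-\kappa\gamma}$ for every~$Q$. We use Theorem~\ref{main} when $\gamma\le1$ and Theorem~\ref{strong} when $\gamma>1$.
\end{proof}

\end{document}
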